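\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{lmodern}

\title{Endpoint and Sharp Estimates for Free Fourier Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\lambda}
\newcommand{\cb}{\mathrm{cb}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Fourier multiplier on $\F_\infty$ whose symbol depends on the exponent of the first segment of a reduced word is completely of weak type $(1,1)$ if and only if its restriction to $\F_1$ is. The free Mikhlin multipliers and the free Hilbert transforms are completely of weak type $(1,1)$. For symbols depending on the first $d\geq 2$ segments, the endpoint transference from $\T^d$ is false. For every $d$ and $1<p<\infty$, the transference holds on $L^p$ with a constant of order $p^2/(p-1)$, and this order is optimal.
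\end{abstract}

\section*{Notation}

$\F_n$: the free group on $n\leq\infty$ generators $g_i$; $\Gamma_i$ is the subgroup generated by $g_i$.\\
The factors of a reduced word $h=g_{i_1}^{k_1}\cdots g_{i_l}^{k_l}$ are its \emph{segments}, and $\|h\|=l$. A product $gh$ is called \emph{reduced} if $\|gh\|=\|g\|+\|h\|$.\\
$\cL_i$, $\cR_i$: the words whose first, resp.\ last, segment is in $\Gamma_i\setminus\{e\}$.\\
$\M$: the tensor product of $B(\ell_2)$ with the von Neumann algebra of $\F_n$, with its usual trace $\tau$. We write $x=\sum_h\hat x(h)\la_h$ with $\hat x(h)\in B(\ell_2)$. A \emph{polynomial} is a finite such sum whose coefficients are finite matrices.\\
$Q_Sx=\sum_{h\in S}\hat x(h)\la_h$, and $L_i=Q_{\cL_i}$, $R_i=Q_{\cR_i}$, $E_i=Q_{\Gamma_i}$, $E=Q_{\{e\}}$.\\
$\T=\mathbb R/\Z$ and $\omega(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. For a function $f$ on $\T$, scalar or operator valued, $f(g_i)$ is obtained by substituting $\la_{g_i}$ for $\omega$.\\
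For $m:\Z^d\to\mathbb C$ bounded, $\tilde M_m$ is the Fourier multiplier on $\T^d$, and $M_m\la_h=m(k_1,\dots,k_d)\la_h$ with $k_j=0$ for $j>\|h\|$. We write $T_\theta$ for $M_m$ when $m(k)=\omega(k\cdot\theta)$.\\
$\nu_t(x)=\tau(\chi_{(t,\infty)}(|x|))$ and $\|x\|_{1,\infty}=\sup_{t>0}t\nu_t(x)$. Both $\nu_{s+t}(x+y)$ and $\nu_{st}(xy)$ are at most $\nu_s(x)+\nu_t(y)$, see [FK86].\\
$\|M\|_{\cb,p}$: the norm of a multiplier on $L^p(\M)$, which is its c.b.\ norm ([Pi98]).\\
$\|M\|_{\cb,w}$: the best $c$ with $\|Mx\|_{1,\infty}\leq c\|x\|_1$ for polynomials, hence for all $x\in L^1(\M)\cap L^2(\M)$. If it is finite, $M$ is \emph{completely of weak type} $(1,1)$. The same notation is used on $\T^d$.\\
$C$: an absolute constant which may change from line to line.

\section{Introduction}

A Mikhlin multiplier on the circle is bounded on $L^p$ for $1<p<\infty$. It is also of weak type $(1,1)$, and this stronger statement gives the correct order $p^2/(p-1)$ of its $L^p$ norm. For the Hilbert transform, the weak type inequality is Kolmogorov's theorem.

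These facts remain true for matrix valued functions, by the work of Randrianantoanina [Ra98], Parcet [Pa09] and Cadilhac, Conde-Alonso and Parcet [CCP22]. The last paper also obtains weak type inequalities for Fourier multipliers on amenable discrete groups, by transference from Schur multipliers. For free groups, Fourier-Schur transference is now known to fail ([GPPW26]).

The $L^p$ theory that concerns us starts with Mei and Ricard [MR17]. They proved that the free Hilbert transforms are completely bounded on $L^p$, with norm $O(p^\gamma)$ as $p\to\infty$, where $\gamma=\log_2(1+\sqrt2)$. Gonz\'alez-P\'erez, Parcet and Xia [GPX22] obtained the same exponent for groups acting on tree-like spaces, and Lu and Xia [LX26] proved boundedness for a class of graph products. Mei and Xu [MX19] showed that, for $d=1$ and $1<p<\infty$,
\begin{equation}\label{old}
\|M_m\|_{\cb,p}\leq C(p,d)\,\|\tilde M_m\|_{\cb,p},
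\end{equation}
with a constant $O(p^4)$ as $p\to\infty$. Mei, Ricard and Xu [MRX22] extended \eqref{old} to every $d$, with an unspecified constant. These works rely on Cotlar's formula, which passes from $p$ to $2p$ and does not reach $p=1$. To our knowledge, the weak type inequality was not known even for the free Hilbert transform on $\F_2$.

In this note we determine what remains of \eqref{old} at $p=1$, and the order in $p$ of its best constant. For $d=1$ we prove (Theorem \ref{main}) that
$$\|\tilde M_m\|_{\cb,w}\leq\|M_m\|_{\cb,w}\leq C\|\tilde M_m\|_{\cb,w}.$$
The free Mikhlin multipliers and the free Hilbert transforms are then completely of weak type $(1,1)$, with $L^p$ norms $O(p^2/(p-1))$. For every $d\geq2$ the second inequality fails on $\F_\infty$, whatever the constant (Theorem \ref{fail}). For every $d$, \eqref{old} holds with $C(p,d)=Cd^C p^2/(p-1)$, and the order in $p$ cannot be lowered (Theorem \ref{sharp}).

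For the endpoint we factor $x=yz$ in $L^2$ and reduce to two paraproducts, close to those of [MR17] and [MRX22]. The complex variable proof of Kolmogorov's theorem, which [Ra98] extends to subdiagonal algebras, uses $(t+F)^{-1}$ for an analytic $F$ with positive real part. Our substitute is a recursion along the tree of $\F_n$ with an energy inequality (Lemma \ref{energy}). For the optimal constant we keep Cotlar's formula. The new point is that the product of the left and right multipliers has a norm of the same order in $p$ as each factor (Lemma \ref{product}).

\section{Two Paraproducts}

In this section $n$ is finite. Let $m_1,\dots,m_n$ be functions on $\Z$ vanishing at $0$. Define $M\la_e=0$ and $M\la_h=m_{i_1}(k_1)\la_h$ for $h=g_{i_1}^{k_1}\cdots g_{i_l}^{k_l}$. We assume that
\begin{equation}\label{hyp}
\Big\|\sum_i\tilde M_{m_i}f_i\Big\|_{1,\infty}\leq\sum_i\|f_i\|_1
\end{equation}
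for all matrix valued trigonometric polynomials $f_i$. Testing on characters gives $|m_i|\leq1$, so $M$ is a contraction on $L^2$. By approximation, \eqref{hyp} holds for $f_i\in L^1(\A)\cap L^2(\A)$, where $\A=B(\ell_2)\bar\otimes L^\infty(\T)$.

The first lemma is the only further use of \eqref{hyp}. Its proof uses random translations in the manner of Stein [St61].

\begin{lemma}\label{jump}
Let $a_i\in\M\cap L^2(\M)$ be supported on $\Gamma_i$, and let $b_i\in L^2(\M)$. Then
$$\Big\|\sum_iML_i(a_ib_i)\Big\|_{1,\infty}\leq C\sum_i\|a_i\|_2\|b_i\|_2.$$
\end{lemma}

\begin{proof}
Denote the sum on the left by $x$, and assume $\sum_i\|a_i\|_2\|b_i\|_2=1$. For $t>0$ put
$$K_t(w)=\tau\big(\min(1,|w|^2/t^2)\big)=\min_q\big\{\tau(q)+t^{-2}\|(1-q)w\|_2^2\big\}.$$
Here $q$ runs over projections, and the minimum is attained at $q=\chi_{(t,\infty)}(|w^*|)$. We have $\nu_t(w)\leq K_t(w)\leq2\|w\|_{1,\infty}/t$ and $K_t(w+w')\leq2K_t(w)+2K_t(w')$.

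Choose isometries $v_l\in B(\ell_2)$, $l\in\F_n$, with orthogonal ranges. Every $w\in L^2(\M)$ can be written uniquely as $w=\sum_{l\notin\cL_i}w_l(g_i)\la_l$ with $w_l\in L^2(\A)$. The map $\rho_i(w)=\sum_lw_lv_l^*$ is an isometry into $L^2(\A)$, and $\rho_i(f(g_i)w)=f\rho_i(w)$ for $f\in\A$. Hence $f_i=\rho_i(a_ib_i)$ satisfies $\|f_i\|_1\leq\|a_i\|_2\|b_i\|_2$. Moreover $x=\sum_i\rho_i^{-1}(F_i)$, where $F_i=\tilde M_{m_i}f_i$.

Let $q_i=\chi_{(t,\infty)}(|F_i^*|)$, $G_i=(1-q_i)F_i$, $H_i=\int_\T G_i$ and $H=\sum_iH_i$. By \eqref{hyp},
\begin{equation}\label{K}
\sum_i\big(\tau(q_i)+t^{-2}\|G_i\|_2^2\big)=\sum_iK_t(F_i)\leq2/t.
\end{equation}
Put $\Phi(H)=\sum_l(Hv_l)\la_l=\sum_i\rho_i^{-1}(H_i)$. Then
$$x-\Phi(H)=\sum_iq_i(g_i)\rho_i^{-1}(F_i)+\sum_i\rho_i^{-1}(G_i-H_i).$$
The terms of the last sum are supported on the disjoint sets $\cL_i$, so they are orthogonal. Taking $q=\bigvee_iq_i(g_i)$, we get $K_t(x-\Phi(H))\leq2/t$ from \eqref{K}.

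It remains to control $H$. On $\T^n$ the functions $G_i(\theta_i)-H_i$ are orthogonal, so the same argument gives $K_t(\sum_iF_i(\theta_i)-H)\leq2/t$. Applying \eqref{hyp} to the translates $f_i(\cdot+\theta_i)$ and integrating over $(\theta_i)\in\T^n$, we also get $K_t(\sum_iF_i(\theta_i))\leq2/t$. Thus $K_t(H)\leq8/t$. The map $\Phi$ is a contraction for the $L^2$ norms and commutes with left multiplication by $B(\ell_2)$, so $K_t(\Phi(H))\leq K_t(H)$. Therefore $\nu_t(x)\leq K_t(x)\leq20/t$.
\end{proof}

Fix a polynomial $y$. Put $y_i=L_iy$, $D=E(yy^*)$ and $D_i=E_i(y_iy_i^*)$. We use two families $\V_0,\V_1$ of subsets of $\F_n$, which are the vertices of a Bass-Serre tree. To each vertex $V$ we attach the following data.
$$
\begin{array}{c|c|c|c|c|c}
 & V & V^\circ & S_V & y_V & D_V\\ \hline
\V_0 & \{l\},\ l\in\F_n & V\setminus\{e\} & \{hl:\ hl\text{ is reduced}\} & y & D\\
\V_1 & \Gamma_il,\ l\notin\cL_i & V\setminus\{l\} & \cR_il & y_i & D_i
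\end{array}
$$
Within each family, the sets $V^\circ$ partition $\F_n\setminus\{e\}$, and two sets $S_V$ are either disjoint or nested. We write $U<V$ if $U,V$ are in the same family and $S_V\subsetneq S_U$. Thus $\{l\}<\{l'\}$ when $l$ is a proper final part of $l'$, counted in segments, and $\Gamma_jl<\Gamma_il'$ when $l'\in\cR_jl$. The predecessors of a vertex form a finite chain. For $z\in L^2(\M)$ and $\alpha=0,1$, define
$$\Pi_\alpha(y,z)=\sum_{V\in\V_\alpha}Q_{V^\circ}(y_V\,Q_{S_V}z).$$
This is a subsum of $yz=\sum_{g,h}\hat y(g)\hat z(h)\la_{gh}$, so $\|\Pi_\alpha(y,z)\|_2\leq\sum_g\|\hat y(g)\|\,\|z\|_2$.

\begin{lemma}\label{para}
We have
$$M(yz)=M(y)z-E(M(y)z)+\sum_{\alpha=0,1}\big[M\Pi_\alpha(y,z)-\Pi_\alpha(My,z)\big].$$
\end{lemma}

\begin{proof}
The symbol of $M$ takes the same value at $g$ and $gh$, except possibly in the following mutually exclusive cases.

(a) $gh=e$.

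(b) $h=g^{-1}l$ is a reduced product and $l\neq e$.

(c) $g=as$ and $h=s^{-1}a'l$ are reduced products, with $a,a',aa'\in\Gamma_i\setminus\{e\}$ for some $i$.

\noindent
The pairs $(g,h)$ in (b) are exactly those occurring in $\Pi_0$, and the pairs in (c) are those occurring in $\Pi_1$. The pairs in (a) contribute $-E(M(y)z)$ to $M(yz)-M(y)z$.
\end{proof}

In the next two lemmas $\alpha$ is fixed, and all vertices belong to $\V_\alpha$.

\begin{lemma}\label{energy}
Given $z\in L^2(\M)$ and $t>0$, there are $\beta_V\in L^2(\M)$, supported on $V$, such that
\begin{gather}
Q_V(y_VQ_{S_V}z)=(t+D_V)\beta_V+\sum_{U<V}Q_V\big(y_VQ_{S_V}(y_U^*\beta_U)\big),\label{rec}\\
\sum_V\big(t\|\beta_V\|_2^2+\|D_V^{1/2}\beta_V\|_2^2\big)\leq\|z\|_2^2.\label{en}
\end{gather}
\end{lemma}

\begin{proof}
Define, by induction on the number of predecessors,
$$\xi_V=Q_{S_V}\Big(z-\sum_{U<V}y_U^*\beta_U\Big),\qquad\beta_V=(t+D_V)^{-1}Q_V(y_V\xi_V).$$
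Then $\beta_V$ is supported on $V$ and \eqref{rec} holds. Let $\eta_V=\xi_V-y_V^*\beta_V$. Since $Q_V(y_Vy_V^*\beta_V)=D_V\beta_V$, we have
\begin{align*}
\|\eta_V\|_2^2&=\|\xi_V\|_2^2-2\langle(t+D_V)\beta_V,\beta_V\rangle+\langle D_V\beta_V,\beta_V\rangle\\
&=\|\xi_V\|_2^2-2t\|\beta_V\|_2^2-\|D_V^{1/2}\beta_V\|_2^2.
\end{align*}
For the immediate successors $W$ of $V$, the sets $S_W$ are disjoint and $\xi_W=Q_{S_W}\eta_V$. So $\sum_W\|\xi_W\|_2^2\leq\|\eta_V\|_2^2$. Likewise, the sum of $\|\xi_V\|_2^2$ over the minimal vertices is at most $\|z\|_2^2$. Adding over the successive generations gives \eqref{en}.
\end{proof}

Put $\Lambda_V(w)=MQ_{V^\circ}(y_VQ_{S_V}w)$ and $\Lambda(w)=\sum_V\Lambda_V(w)=M\Pi_\alpha(y,w)$. These maps commute with right multiplication by $B(\ell_2)$. The next lemma expresses the last term of \eqref{rec} through $\Lambda$ itself.

\begin{lemma}\label{shift}
Let $X=\sum_V\sum_{U<V}\Lambda_V(y_U^*\beta_U)$, the sum being taken coefficientwise.

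(i) If $\alpha=0$, let $\beta=\sum_U\beta_U$. Then
$$X=\Lambda(y^*)\beta-\sum_j\Lambda(R_jy^*)L_j\beta.$$

(ii) If $\alpha=1$, let $\beta_j$ be the sum of the $\beta_U$ over the cosets $U=\Gamma_jl$. For $c\in\Gamma_j$, let $\beta_{j,c}$ be the part of $\beta_j$ supported on $\{c^{-1}l:l\notin\cL_j\}$, and let $w_{j,c}=(1-R_j)(y_j^*\la_c^{-1})$. Then
$$X=\sum_j\big(\Lambda(y_j^*)-MD_j\big)\beta_j-\sum_j\sum_{c\in\Gamma_j}\Lambda(w_{j,c})\la_c\beta_{j,c}.$$
\end{lemma}

\begin{proof}
Since $y$ is a polynomial, each Fourier coefficient of these identities involves finitely many coefficients of the $\beta_U$. By linearity, we may assume that only one $\beta_U$ is nonzero and that it is supported on one word.

Suppose $V^\circ\neq\emptyset$. Then all words of $V^\circ\cup S_V$ lie in the same set $\cR_i$. Denote by $\V^j$ the set of such $V$ for which $i\neq j$. We have
\begin{equation}\label{out}
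\sum_{V\in\V^j}\Lambda_V(w)=\Lambda((1-R_j)w).
\end{equation}
If $V\in\V^j$ and $l\in\cL_j$, then $Vl$ is a vertex with $(Vl)^\circ=V^\circ l$, $S_{Vl}=S_Vl$ and $y_{Vl}=y_V$. Also $s$ and $sl$ have the same first segment for $s\in V^\circ$. Hence
\begin{equation}\label{tr}
\Lambda_{Vl}(w\la_l)=\Lambda_V(w)\la_l.
\end{equation}

(i) If $U=\{l\}$ with $l\in\cL_j$, the vertices above $U$ are the $Vl$ with $V\in\V^j$. By \eqref{out} and \eqref{tr}, $X=\Lambda((1-R_j)y^*)\beta_U$. If $U=\{e\}$, then $X=\Lambda(y^*)\beta_U$.

(ii) If $U=\Gamma_jl$ with $l\notin\cL_j$, the vertices above $U$ are the $Vcl$ with $V\in\V^j$ and $c\in\Gamma_j\setminus\{e\}$, each occurring once. So
$$\sum_{V>U}\Lambda_V(w\la_l)=\sum_{c\neq e}\Lambda\big((1-R_j)(w\la_c^{-1})\big)\la_{cl}.$$
Take $w=y_j^*\la_a$ with $a\in\Gamma_j$, and replace $c$ by $ca$. We obtain
\begin{equation}\label{al}
\sum_{V>U}\Lambda_V(y_j^*\la_{al})=\sum_{c\in\Gamma_j}\Lambda(w_{j,c})\la_c\la_{al}-\Lambda(w_{j,a^{-1}})\la_{a^{-1}}\la_{al}.
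\end{equation}
Now $y_j^*$ is supported on $\cR_j=S_{\Gamma_j}$. Therefore $w_{j,e}=0$, and \eqref{al} with $a=l=e$ gives
$$\sum_{c\in\Gamma_j}\Lambda(w_{j,c})\la_c=\Lambda(y_j^*)-\Lambda_{\Gamma_j}(y_j^*)=\Lambda(y_j^*)-MD_j.$$
Inserting this in \eqref{al} proves (ii).
\end{proof}

\begin{thm}\label{key}
Assume \eqref{hyp}. For every polynomial $y$, every $z\in L^2(\M)$ and $\alpha=0,1$,
$$\|M\Pi_\alpha(y,z)\|_{1,\infty}\leq C\|y\|_2\|z\|_2.$$
\end{thm}

\begin{proof}
Fix $y$ with $\|y\|_2=1$, and let $A=\sup\{\|\Lambda(z)\|_{1,\infty}:\|z\|_2\leq1\}$. The map $\Lambda$ is bounded on $L^2$, and $\Lambda(z)=q\Lambda(z)$ for a finite rank projection $q\in B(\ell_2)$ depending only on $y$. So $A<\infty$.

Let $\|z\|_2\leq1$ and $t>0$. Apply $MQ_{V^\circ}$ to \eqref{rec} and sum over $V$. This gives $\Lambda(z)=x_1+x_2+X$, with $X$ as in Lemma \ref{shift} and
$$x_1=t\sum_VMQ_{V^\circ}\beta_V,\qquad x_2=\sum_VMQ_{V^\circ}(D_V\beta_V).$$
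By \eqref{en}, $\|x_1\|_2^2\leq t$, so $\nu_t(x_1)\leq1/t$. If $\alpha=0$, then $x_2=D^{1/2}M(D^{1/2}\beta)$ and $\|x_2\|_1\leq1$. If $\alpha=1$, then $x_2=\sum_jML_j(D_j^{1/2}\cdot D_j^{1/2}\beta_j)$, where
$$\sum_j\|D_j^{1/2}\|_2^2\leq1,\qquad\sum_j\|D_j^{1/2}\beta_j\|_2^2\leq1.$$
Lemma \ref{jump} then applies. In both cases $\nu_t(x_2)\leq C/t$.

The element $w_{j,c}\la_c$ is the part of $y_j^*$ supported on the words with last segment $c$. Hence $\sum_{j,c}\|w_{j,c}\|_2^2\leq1$, and only finitely many $w_{j,c}$ are nonzero. By Lemma \ref{shift} and \eqref{en}, $X$ is a finite sum
$$X=\sum_r\big(\Lambda(u_r)-u_r'\big)b_r,\qquad\sum_r\|u_r\|_2^2\leq2,\qquad\sum_r\|b_r\|_2^2\leq2/t.$$
For $\alpha=0$ all $u_r'$ vanish. For $\alpha=1$ they are $MD_1,\dots,MD_n$ and zeros. Choose isometries $v_r\in B(\ell_2)$ with orthogonal ranges. Then $X=wb$, where
$$w=\Lambda\Big(\sum_ru_rv_r^*\Big)-\sum_ru_r'v_r^*,\qquad b=\sum_rv_rb_r.$$
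The first term of $w$ has weak norm at most $\sqrt2A$. The second is $0$ or has the form $\sum_jML_j(D_j^{1/2}\cdot D_j^{1/2}v_j^*)$, so its weak norm is at most $C$ by Lemma \ref{jump}. Thus $\|w\|_{1,\infty}\leq3A+C$ and $\|b\|_2^2\leq2/t$. It follows that
$$\nu_t(X)\leq\nu_{18t}(w)+\nu_{1/18}(b)\leq\frac{A}{6t}+\frac Ct.$$
Adding the three estimates, we get $3t\,\nu_{3t}(\Lambda(z))\leq A/2+C$. So $A\leq A/2+C$, and $A\leq2C$ because $A$ is finite.
\end{proof}

\section{Transference at the Endpoint}

We now allow $n=\infty$. In this section the symbols depend on the first segment only.

\begin{thm}\label{general}
Let $(m_i)$ be functions on $\Z$ vanishing at $0$ which satisfy \eqref{hyp} for all finite sums, and let $M$ be the associated multiplier on $\F_n$. Then
$$\|M\|_{\cb,w}\leq C,\qquad\|M\|_{\cb,p}\leq C\frac{p^2}{p-1}\quad(1<p<\infty).$$
\end{thm}

\begin{proof}
A polynomial $x$ involves finitely many generators, so we may take $n$ finite. Let first $y$ be a polynomial and $z\in L^2(\M)$. The first two terms in Lemma \ref{para} have $L^1$ norm at most $\|y\|_2\|z\|_2$. Theorem \ref{key} bounds $M\Pi_\alpha(y,z)$. It also bounds $\Pi_\alpha(My,z)$, because the symbols $m_i=\frac12\chi_{\Z\setminus\{0\}}$ satisfy \eqref{hyp} and give the multiplier $\frac12(1-E)$. Hence
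$$\|M(yz)\|_{1,\infty}\leq C\|y\|_2\|z\|_2.$$
By polar decomposition, $x=yz$ with $y,z$ bounded and $\|y\|_2^2=\|z\|_2^2=\|x\|_1$. Approximate $y$ in $L^2$ by polynomials $y'$. Then $M(y'z)\to Mx$ in $L^2$, and the weak type inequality follows.

Splitting $x$ at height $t$ gives
$$\nu_{2t}(Mx)\leq Ct^{-1}\|x\chi_{(t,\infty)}(|x|)\|_1+t^{-2}\|x\chi_{[0,t]}(|x|)\|_2^2.$$
Integration against $t^{p-1}dt$ yields $\|M\|_{\cb,p}\leq C/(p-1)$ for $1<p\leq3/2$. The other values of $p$ follow by interpolation with $L^2$ and duality. Indeed, the adjoint of $M$ has the conjugate symbol, and conjugating all entries of the coefficients $\hat x(h)$ preserves the $L^p$ norms.
\end{proof}

\begin{thm}\label{main}
Let $m$ be a bounded function on $\Z$ and $1\leq n\leq\infty$. Then $M_m$ is completely of weak type $(1,1)$ on $\F_n$ if and only if $\tilde M_m$ is completely of weak type $(1,1)$ on $\T$. Moreover,
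$$\|\tilde M_m\|_{\cb,w}\leq\|M_m\|_{\cb,w}\leq C\|\tilde M_m\|_{\cb,w},$$
and $\|M_m\|_{\cb,p}\leq C\frac{p^2}{p-1}\|\tilde M_m\|_{\cb,w}$ for $1<p<\infty$.
\end{thm}

\begin{proof}
The first inequality is obtained by restriction to $\Gamma_1$. For the others, assume $\|\tilde M_m\|_{\cb,w}=1$. Then $|m(0)|\leq1$, and the symbols $m_i=\frac14(m-m(0))$ satisfy \eqref{hyp}. Since $M_m=m(0)\,\mathrm{id}+4M$, Theorem \ref{general} applies.
\end{proof}

\begin{corollary}\label{Mik}
Suppose $|m(k)|\leq1$ and $|k|\,|m(k)-m(k-1)|\leq1$ for all $k\in\Z$. Then $\|M_m\|_{\cb,w}\leq C$, and $\|M_m\|_{\cb,p}\leq Cp^2/(p-1)$ for $1<p<\infty$.
\end{corollary}

\begin{proof}
The piecewise linear extension of $m$ to $\mathbb R$ is Lipschitz and satisfies $|m(\xi)|\leq1$ and $|\xi m'(\xi)|\leq2$. By [CCP22, Theorem A], a Mikhlin multiplier $T$ on $\mathbb R$ is of weak type $(1,1)$ on matrix valued functions, with a constant independent of the size of the matrices. We pass to $\T$ by de Leeuw's argument. Take a Schwartz function $\varphi$ with $\varphi\geq1$ on $[0,1]$, and put $\varphi_N=\varphi(\cdot/N)$. For a trigonometric polynomial $f$, we have $\|T(\varphi_Nf)-\varphi_N\tilde M_mf\|_2=O(N^{-1/2})$ because $m$ is Lipschitz. So
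$$N\nu_{2t}(\tilde M_mf)\leq\nu_{2t}(\varphi_N\tilde M_mf)\leq CN\|f\|_1/t+o(1)\qquad(N\to\infty).$$
Thus $\|\tilde M_m\|_{\cb,w}\leq C$, and we conclude by Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{Hilb}
For $|\varepsilon_j|\leq1$ and $|z_i|=1$, consider the free Hilbert transform of \textup{[MR17]} and the translation of \textup{[MX19]},
$$H_\varepsilon\la_h=\varepsilon_{\mathrm{sgn}(k_1)i_1}\la_h,\qquad T_z\la_h=z_{i_1}^{k_1}\la_h\qquad(h=g_{i_1}^{k_1}\cdots g_{i_l}^{k_l}),$$
with $H_\varepsilon\la_e=\varepsilon_0\la_e$ and $T_z\la_e=\la_e$. Both are completely of weak type $(1,1)$ with an absolute constant. Their c.b.\ norms on $L^p$ are at most $Cp^2/(p-1)$.
\end{corollary}

\begin{proof}
Since $E$ is a contraction on every $L^p$, we may change the symbols to $0$ at $e$. It remains to check \eqref{hyp} up to a constant. For $T_z$ we have $\|\tilde M_{m_i}f\|_1\leq2\|f\|_1$. For $H_\varepsilon$,
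$$\sum_i\tilde M_{m_i}f_i=P_+\Big(\sum_i\varepsilon_if_i\Big)+P_-\Big(\sum_i\varepsilon_{-i}f_i\Big),$$
where $P_\pm$ are the projections onto the positive and negative frequencies. These are completely of weak type $(1,1)$ on $\T$, by [Ra98] or Corollary \ref{Mik}.
\end{proof}

\noindent{\bf Remark.} Both corollaries contain the classical Hilbert transform. So the order $p^2/(p-1)$ is optimal, and the weak $L^1$ norm cannot be replaced by the $L^1$ norm.

\section{Failure for Two Segments}

The following example is a discrete form of the oscillatory kernels studied by Chanillo and Christ [CC87]. The associated linear operator is of weak type $(1,1)$. On $\F_\infty$ a bilinear operator appears as well, and for it the oscillation can be cancelled.

\begin{thm}\label{fail}
For every $d\geq2$ there is a bounded function $m$ on $\Z^d$ such that $\tilde M_m$ is completely of weak type $(1,1)$ on $\T^d$, while $M_m$ is not completely of weak type $(1,1)$ on $\F_\infty$.
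\end{thm}

\begin{proof}
Choose odd primes $p_j$ with $p_{j+1}\geq4^{j+2}n_j$, where $n_j=p_1+\dots+p_j$ and $n_0=0$. Let $m=\sum_{j\geq1}m_j$, where
$$m_j(k)=\frac1{p_j}\sum_{s=0}^{p_j-1}\omega\Big(\frac{(k_1-k_2)s-2s^2}{p_j}\Big).$$
These are Gauss sums, so $|m_j|=p_j^{-1/2}$ and
\begin{equation}\label{tail}
\sum_{i>j}\|m_i\|_\infty\leq2p_{j+1}^{-1/2}\leq2^{-j-1}n_j^{-1/2}\qquad(j\geq1).
\end{equation}
The operator $\tilde M_{m_j}$ is an average of $p_j$ translations with unimodular coefficients.

Given a matrix valued polynomial $f$ on $\T^d$ and $t>0$, write $f=\sum_jf_j$ with $f_j=f\chi_{(tn_{j-1},tn_j]}(|f|)$. Then $\sum_j\|f_j\|_1=\|f\|_1$. We split $\tilde M_mf=\sum_{i,j}\tilde M_{m_i}f_j$ into three parts. For $j\geq2$, the sum over $i<j$ is a combination of $n_{j-1}$ translates of $f_j$, so its right support has trace at most $\|f_j\|_1/t$. The part $i=j$ has $L^1$ norm at most $\|f\|_1$. The part $i>j$ has $L^2$ norm at most $(t\|f\|_1)^{1/2}$, by \eqref{tail} and $\|f_j\|_2^2\leq tn_j\|f\|_1$. Hence $\nu_{2t}(\tilde M_mf)\leq3\|f\|_1/t$.

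Now fix $N\geq3$, and put $q=p_1\cdots p_N$ and $r=4n_N$. Every point of $\T$ can be written uniquely as $u+\sum_{j\leq N}s_j/p_j$ with $0\leq u<1/q$ and $s_j\in\Z/p_j\Z$. Define
$$a\Big(u+\sum_js_j/p_j\Big)=\omega\Big(qu+\sum_js_j^2/p_j\Big),\qquad a_\theta=a(\cdot+\theta).$$
The function $a$ is unimodular with mean zero, and for $j\leq N$,
\begin{equation}\label{quad}
a_{s/p_j}\,a_{-s/p_j}=\omega(2s^2/p_j)\,a^2.
\end{equation}
With the matrix units $e_{ii'}$ of $B(\ell_2)$, let
$$u_\theta=\sum_{i,i'\leq r}e_{ii'}\otimes a_\theta(g_i)a_{-\theta}(g_{i'}),\qquad\delta_\theta=\sum_{i\leq r}e_{ii}\otimes(a_\theta a_{-\theta})(g_i),$$
and $x=u_0-\delta_0$. Each $u_\theta$ is a column times a row, so its support has trace at most $1$ and $\|u_\theta\|_1\leq r$. Also $|\delta_0|$ is a projection of trace $r$. We have $\|x\|_1\leq2r$ and $\|x\|_2\leq r$.

Since $a$ has mean zero, $x$ is supported on words with two segments, and $T_{(\theta,-\theta,0,\dots,0)}x=u_\theta-\delta_\theta$. By \eqref{quad},
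$$M_mx=x'-N\delta_0+x'',\qquad x''=\sum_{j>N}M_{m_j}x,$$
where $x'$ is a combination of $n_N=r/4$ elements $u_\theta$. By \eqref{tail}, $\|x''\|_2^2\leq r/4$. Therefore
$$r=\nu_{N-1/2}(N\delta_0)\leq\nu_{1/2}(x')+\nu_1(x'')+\nu_{N-2}(M_mx)\leq r/2+\nu_{N-2}(M_mx).$$
So $\|M_mx\|_{1,\infty}\geq\frac{N-2}4\|x\|_1$, and $N$ is arbitrary.
\end{proof}

\noindent{\bf Remark.} Theorem \ref{fail} concerns general weak type symbols. We do not know whether $M_m$ is of weak type $(1,1)$ for the H\"ormander-Mikhlin symbols on $\Z^d$ considered in [MRX22], when $d\geq2$.

\section{Transference with the Optimal Constant}

This section is independent of the previous ones. Fix $d\geq1$ and $m$ on $\Z^d$. We write $M=M_m$, and $m(h)$ for the symbol of $M$ at a word $h$. Let $M^\circ x=(Mx^*)^*$, which has symbol $\overline{m(h^{-1})}$. For $2\leq p<\infty$ put
$$\kappa_p=\|\tilde M_m\|_{\cb,p},\qquad\mu_p=\|M\|_{\cb,p}=\|M^\circ\|_{\cb,p},\qquad\sigma_p=\|MM^\circ\|_{\cb,p}.$$
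Testing on characters gives $\kappa_2\leq\kappa_p$ and $\mu_2\leq\mu_p$. By interpolation, $\kappa_p$ and $\mu_p$ are nondecreasing. They do not change when $m$ is replaced by $\bar m$. The sign $\lesssim$ hides a factor at most $Cd^C$, independent of $p$, $n$ and $m$.

We use the transference principle of [CW76], as in [MX19]. If $X$ is a linear map into polynomials, then $\theta\mapsto XT_\theta Mx$ is the image of $\theta\mapsto XT_\theta x$ under $\tilde M_m$. Hence
\begin{equation}\label{CW}
\Big(\int_{\T^d}\|XT_\theta Mx\|_p^p\,d\theta\Big)^{1/p}\leq\kappa_p\sup_\theta\|XT_\theta x\|_p.
\end{equation}
The bound $\kappa_p$ for matrix coefficients applies here because $\F_n$ is residually finite, so that the $L^p$ norm of a polynomial is a limit of its norms in finite quotients.

Let $P_j$ be the projection onto the words with $\|h\|=j$. If $\|h\|\geq j$, write $h=h'h''$ as a reduced product with $\|h'\|=j$, and put
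$$X_j\la_h=e_{e,h''}\otimes\la_{h'},$$
where the $e_{g,h}$ are matrix units in an additional factor $B(\ell_2(\F_n))$. Put $X_j\la_h=0$ if $\|h\|<j$. Note that $P_jx$ is one entry of the row $X_jx$, so the next lemma also holds with $P_j$ in place of $X_j$.

\begin{lemma}\label{short}
For $2\leq p<\infty$, $j\leq2d$ and $\theta\in\T^d$,
$$\|X_jT_\theta x\|_p\lesssim\|x\|_p,\qquad\|X_jMx\|_p\lesssim\kappa_p\|x\|_p.$$
\end{lemma}

\begin{proof}
The map $X_jT_\theta$ is a contraction for $p=2$. By interpolation, the first inequality reduces to $p=\infty$. We use the Khintchine inequality of Ricard and Xu [RX06]. It says that if $w=P_jw$ has operator coefficients, then $\|w\|_\infty$ is at most $2j+1$ times the supremum of the norms of the matrices
$$\big[\hat w(gh)\big]_{\|g\|=l,\ \|h\|=j-l},\qquad\Big[\sum_{a\in\Gamma_i\setminus\{e\}}\hat w(gah)\la_a\Big]_{\substack{g\notin\cR_i,\ \|g\|=l\\ h\notin\cL_i,\ \|h\|=j-l-1}}.$$
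Take $w=X_jx$, and join the column index $h$ with the index $h''$. The first matrix becomes a submatrix of $[\hat x(gh)]_{g,h}$ from which the diagonal blocks $\cR_i\times\cL_i$ have been removed. The second becomes a submatrix of $[(E_i-E)(\la_g^{-1}x\la_h^{-1})]_{g\notin\cR_i,h\notin\cL_i}$. Both $[\hat x(gh)]$ and $[E_i(\la_g^{-1}x\la_h^{-1})]$ are compressions of $x$ in the regular representation, up to a relabelling of rows and columns. So our matrices have norm at most $2\|x\|_\infty$. Replacing $x$ by $T_\theta x$ multiplies their rows and columns by unimodular scalars and rotates $\la_{g_i}$, which does not change their norms. Thus $\|X_jT_\theta x\|_\infty\leq2(2j+1)\|x\|_\infty$.

For the second inequality, note that $X_jT_\theta x=T_\theta(X_jx)u_\theta$, with a diagonal unitary $u_\theta$ on $\ell_2(\F_n)$ that accounts for the segments of $h''$. So $X_jMx=P_jT_{-\theta}(X_jT_\theta Mx)u_\theta^*$. By the first inequality, $\|X_jMx\|_p\lesssim\|X_jT_\theta Mx\|_p$ for every $\theta$. We conclude by \eqref{CW}.
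\end{proof}

The next lemma is Cotlar's formula modulo short words, as used in [MX19], [MRX22] and [LX26], with an estimate of the error.

\begin{lemma}\label{cotlar}
Let $2\leq p<\infty$, and let $x$ be a polynomial with $\|x\|_{2p}=1$. Then
$$\|Mx\|_{2p}^2\leq2\mu_p\|Mx\|_{2p}+Cd^C\big(\kappa_{2p}^2+\kappa_{2p}\mu_p+\sigma_p\big).$$
\end{lemma}

\begin{proof}
Given $g,h$, write $g=g's$ and $h=h's$ as reduced products with $\|s\|$ maximal. Let $B_{j,l}(x,y)$ be the part of $xy^*=\sum_{g,h}\hat x(g)\hat y(h)^*\la_{gh^{-1}}$ coming from the pairs with $\|g'\|=j$ and $\|h'\|=l$. Identifying the matrix unit $e_{e,e}$ with $1$, we have
$$B_{j,l}(x,y)=X_jx(X_ly)^*-X_{j-1}x(X_{l-1}y)^*+P_{j-1}x(P_{l-1}y)^*,$$
where the last two terms are omitted if $jl=0$. Indeed, the first term collects the pairs which agree after deleting $j$ initial segments of $g$ and $l$ of $h$. The other two remove those for which the $j$-th segment of $g$ equals the $l$-th segment of $h$. Put $B=\sum_{j,l\leq d}B_{j,l}$.

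If $\|g'\|>d$, then $m(gh^{-1})=m(g)$. If $\|h'\|>d$, then $m(hg^{-1})=m(h)$. Hence
$$\big(m(g)-m(gh^{-1})\big)\overline{\big(m(h)-m(hg^{-1})\big)}=0$$
for all pairs not occurring in $B$. This means that
\begin{align*}
Mx(Mx)^*&=M(x(Mx)^*)+M^\circ((Mx)x^*)-MM^\circ(xx^*)\\
&\quad+B(Mx,Mx)-MB(x,Mx)-M^\circ B(Mx,x)+MM^\circ B(x,x).
\end{align*}
Take $L^p$ norms. The first line on the right contributes at most $2\mu_p\|Mx\|_{2p}+\sigma_p$. By H\"older's inequality and Lemma \ref{short}, the second line is $\lesssim\kappa_{2p}^2+\kappa_{2p}\mu_p+\sigma_p$.
\end{proof}

The obvious bound $\sigma_p\leq\mu_p^2$ would lead to the exponent $\log_2(1+\sqrt2)$. We avoid it by testing $MM^\circ x$ against $L^q$ with $q\leq4$.

\begin{lemma}\label{product}
We have $\mu_p\lesssim\kappa_p$ for $2\leq p\leq4$, and $\sigma_p\lesssim\kappa_p\mu_p$ for $2\leq p<\infty$.
\end{lemma}

\begin{proof}
For $M=T_\theta$ we have $\mu_2=\sigma_2=\kappa_4=1$. So Lemma \ref{cotlar} and interpolation give $\|T_\theta\|_{\cb,p}\lesssim1$ for $2\leq p\leq4$. For such $p$ and general $m$, we get $\|Mx\|_p\lesssim\|T_\theta Mx\|_p$ for every $\theta$. Then \eqref{CW} gives $\mu_p\lesssim\kappa_p$, and $\sigma_p\leq\mu_p^2\lesssim\kappa_p\mu_p$.

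Let $p>4$, and define $q\in(2,4)$ by $1/p+1/q=1/2$. Write $x=x'+x''$ with $x'=\sum_{j\leq2d}P_jx$. By Lemma \ref{short}, $\|x''\|_p\lesssim\|x\|_p$ and
$$\|MM^\circ x'\|_p\leq\mu_p\|Mx'\|_p\lesssim\kappa_p\mu_p\|x\|_p.$$
Suppose $\|g\|>2d$, and let $h$ be any word. If more than $d$ segments of $g$ cancel in $gh$, then $m(h)=m(g^{-1})$. Otherwise $m(gh)=m(g)$. So
$$\big(m(g)-m(gh)\big)\overline{\big(m(g^{-1})-m(h)\big)}=0.$$
With $\bar M=M_{\bar m}$, this gives for every polynomial $y$
$$(MM^\circ x'')\,y=(Mx'')(\bar My)+M\big((M^\circ x'')y\big)-M(x''\,\bar My).$$
The $L^2$ norm of the right side is at most
$$(\mu_p\mu_q+\mu_2\mu_p+\mu_2\mu_q)\|x''\|_p\|y\|_q\leq3\mu_p\mu_q\|x''\|_p\|y\|_q.$$
Take the supremum over $\|y\|_q\leq1$. Since $\mu_q\lesssim\kappa_q\leq\kappa_p$, we obtain $\|MM^\circ x''\|_p\lesssim\kappa_p\mu_p\|x\|_p$.
\end{proof}

\begin{thm}\label{sharp}
For every $d\geq1$, $1\leq n\leq\infty$, $1<p<\infty$ and every bounded $m$ on $\Z^d$,
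$$\|M_m\|_{\cb,p}\leq Cd^C\,\frac{p^2}{p-1}\,\|\tilde M_m\|_{\cb,p}.$$
If $n\geq2$, the order $p^2/(p-1)$ is optimal for every $d$, both as $p\to1$ and as $p\to\infty$.
\end{thm}

\begin{proof}
By duality we may assume $p\geq2$. By Lemmas \ref{cotlar} and \ref{product}, if $\|x\|_{2p}=1$, then $u=\|Mx\|_{2p}$ satisfies
$$u^2\leq2\mu_pu+Cd^C\kappa_{2p}(\kappa_{2p}+\mu_p).$$
Either $u\leq\kappa_{2p}+\mu_p$, or we divide by $u$. In both cases we get
$$\mu_{2p}\leq2\mu_p+Cd^C\kappa_{2p}.$$
Given $p$, choose $N\geq0$ with $2\leq p/2^N<4$. We iterate, starting from $\mu_{p/2^N}\lesssim\kappa_{p/2^N}$, and find
$$\mu_p\lesssim\sum_{j=0}^N2^j\kappa_{p/2^j}\leq p\,\kappa_p.$$

For the optimality, take $m(k)=(-1)^{k_1}$. Then $\tilde M_m$ is a translation and has c.b.\ norm $1$. The symbol of $M_m$ at $(g_1g_2^2)^l$ is $-1$ for $l>0$ and $1$ for $l\leq0$. So on the subgroup generated by $g_1g_2^2$, $M_m$ acts as $1-2P_+$, where $P_+$ is the projection of $L^p(\T)$ onto the positive frequencies. The norm of this operator is of order $p^2/(p-1)$.
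\end{proof}

\noindent{\bf Remark.} We have not tried to optimize the power of $d$.

\end{document}
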